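\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theo}{Theorem}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\PP{\mathbb{P}}
\def\SN{\mathfrak{S}_n}
\def\AN{\mathfrak{B}_n}
\def\Ass{\mathrm{Assoc}}
\def\grt{\mathfrak{grt}_1}
\def\Hom{\mathrm{Hom}}
\def\tr{\operatorname{tr}}
\def\wt{\operatorname{wt}}
\def\ch{\operatorname{ch}}
\def\Sp{\operatorname{Sp}}
\def\ii{\mathrm{i}}
\def\ee{\mathbf{e}}
\def\dd{\mathrm{d}}
\def\s{\sigma}
\def\sss{\mathbf{s}}
\def\HH{\mathcal{H}}
\def\UU{\mathcal{U}}
\def\cA{\mathcal{A}}
\def\cM{\mathcal{M}}
\def\Mb{\overline{M}}
\def\Ph{\Phi^{\sharp}}

\title{{\bf On the unitary representation theory of braid groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} Marin's dictionary compares representations of infinitesimal braids with representations of the braid group $B_n$ over formal power series. We construct a convergent rational Drinfeld associator for which this dictionary holds at numerical values of the parameter. On Hermitian matrices this associator continues analytically, and it identifies Hermitian triples of sum zero with unitary triples of product one, in a range of spectra which is shown to be optimal. In this range the dictionary becomes an isomorphism between two explicit categories of unitary representations. In particular, a unitary representation of $B_n$ comes from infinitesimal braids as soon as the spectrum of $\s_1^2$ lies in an arc of length less than $2\pi/(2n-3)$.

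\bigskip

\noindent{\bf Table of contents.}\\
{\bf 1\ \ \ Introduction}\\
{\bf 2\ \ \ Preliminaries}\\
{\bf 3\ \ \ Associators on Hermitian matrices}\\
{\bf 4\ \ \ Unitary representation theory}\\
{\bf 5\ \ \ Basic applications}

\section{Introduction}

\subsection{Overview}

A Drinfeld associator $\Phi$ turns a representation $\rho$ of the algebra $\AN$ of infinitesimal braids into a representation $\widehat{\Phi}(\rho)$ of $B_n$ over the formal power series in $h$. The main theorem of Marin \cite[theorem 1]{Ma} says that $\widehat{\Phi}$ is compatible with sums, tensor products and duals, that it preserves irreducibility and indecomposability, and that it does not change the spaces of intertwiners, up to extension of scalars. Marin also proves that $\widehat{\Phi}(\rho)$ is formally unitary when $\rho$ is unitary. He deduces ordinary unitary representations for $h$ in an unspecified neighbourhood of $0$, after twisting the coefficients by a non-canonical field isomorphism.

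We strengthen this theorem in two directions: $h$ becomes a number in a specified range, and the functor becomes bijective onto a category which is described in terms of $B_n$ alone. We construct one even associator $\Phi$ with \emph{rational} coefficients which has the following properties.
\begin{enumerate}
\item It is convergent. For arbitrary $\rho$, the dictionary holds at every small $h\neq0$, with a bound independent of the dimension (propositions \ref{rational} and \ref{small}).
\item It defines a bijection from Hermitian solutions of $A+B+C=0$ to Hermitian solutions of $e^{2\pi\ii a}e^{2\pi\ii b}e^{2\pi\ii c}=1$ with the same spectra, whenever these spectra are \emph{subcritical} (theorem \ref{triples}). No construction has the same properties at the first critical spectrum on a ray (proposition \ref{optimal}).
\item At $h=\ii\pi$, it is an isomorphism from the category of subcritical unitary representations of $\AN$ to the category of unitary representations of $B_n$ endowed with balanced subcritical logarithms of the Dehn twists (theorem \ref{main}). This is our main result.
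\item If $\Lambda$ is an interval of length less than $1/(2n-3)$, it identifies \emph{all} unitary representations of $\AN$ with $\Sp t_{12}\subset\Lambda$ with \emph{all} unitary representations of $B_n$ with $\Sp\s_1^2\subset e^{2\pi\ii\Lambda}$ (theorem \ref{arc}). This constant is optimal for $n=3$, and optimal up to a factor $4$ for every $n$.
\end{enumerate}

\subsection{Motivations}

Two questions are left open in \cite{Ma}. One is the existence of a convergent associator in $\Ass_1(\R)$. The other one is the inverse problem: which representations of $B_n$ come from $\AN$?

The KZ associator converges, and the inverse problem for KZ monodromy has a classical solution near the trivial representation (see Kohno \cite{Ko}). This does not settle the unitary case, because a Fuchsian system with Hermitian residues need not have unitary monodromy (see de Borbon and Panov \cite{BP1}). Rational associators which converge $p$-adically were built by Alekseev, Podkopaeva and \v{S}evera \cite{APS}. Real even associators are known as well: the one of Alekseev and Torossian \cite{AT,SW}, and the midpoint between the KZ associator and its mirror image in the Grothendieck--Teichm\"uller torsor (see \cite{RW}). We know of no earlier rational associator which converges in the archimedean sense, nor of any result on the continuation of a real associator to large Hermitian arguments.

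For small spectra, the additive and multiplicative moduli spaces were identified by Jeffrey \cite{Je}. The multiplicative one depends on the spectra through wall-crossing for parabolic bundles \cite{BH,AW,Be}, and we borrow this idea in proposition \ref{trivial}. Related correspondences for rank one residues along hyperplane arrangements are due to de Borbon and Panov \cite{BP2,BP3}. What is needed for braids is an identification given by an associator, since only then is it compatible with the braid relations for all $n$. Precise ranges of unitarity were previously obtained for special constructions, such as Hecke algebras (Wenzl \cite{We}) and the Katz--Long--Moody construction (Negami \cite{Ne}).

\subsection{Outline of the results}

Part 2 collects known facts. The key one is Drinfeld's observation that associators form an affine space, once each of them is replaced by the vector field which describes its rescaling. In part 3 we average the vector fields of the KZ associator and of its mirror image. The result is defined wherever two Riemann--Hilbert problems are solvable, and it is tangent to the unitary locus. Compactness then allows us to follow its flow up to the first wall. In part 4 we prove that this flow preserves the braid relations, by means of a triviality criterion for vector bundles on $\Mb_{0,n+1}$. Following the flow backwards contracts a unitary representation of $B_n$ to a representation of $\SN$, and the derivative at the end point is the required representation of $\AN$. Part 5 gives explicit forms of the result.

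\subsection{Beyond}

Our range is exact as a condition on the spectra of triples, and it is exact for every irreducible representation of the Iwahori--Hecke algebra of dimension at least $2$. We do not claim that it is the largest range of unitarity for each individual $\rho$. We have not determined the best constants in theorem \ref{arc} for $n\geq4$. The real associator $\Theta$ below is canonical, but its rational modification depends on choices. Finally, the most general form of the inverse problem in \cite{Ma}, which allows subquotients and non-unitary representations, remains open.

\bigskip

\noindent{\bf General Notations.} Representations are complex and finite-dimensional, and $n\geq3$. The words ``Hermitian'' and ``unitary'' refer to a positive definite form, and $X^\dagger$ is the adjoint of $X$. We write $\ee(X)=\exp(2\pi\ii X)$ and $[r]=\{1,\dots,r\}$. The \emph{width} of a matrix is the diameter of its spectrum. A matrix $X$ of width less than $1$ is called \emph{narrow}. In that case $X$ is a polynomial in $\ee(X)$, and $\ee$ is locally biholomorphic at $X$.

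\section{Preliminaries}

\subsection{Braids and infinitesimal braids}

Let $\s_1,\dots,\s_{n-1}$ be the Artin generators of $B_n$, let $s_i\in\SN$ be their images, and let $P_n$ be the pure braid group. We put $\gamma_r=(\s_1\cdots\s_{r-1})^r$ and $\delta_r=\gamma_r\gamma_{r-1}^{-1}$. Then $\delta_{r+1}=\s_r\delta_r\s_r$, and $\delta_r$ is a product of $r-1$ conjugates of $\s_1^2$.

The algebra $\AN$ is generated by $\SN$ and by elements $t_{ij}=t_{ji}$, $i\neq j$. The relations are $st_{ij}s^{-1}=t_{s(i)s(j)}$ and, for distinct indices, $[t_{ij},t_{kl}]=[t_{ij},t_{ik}+t_{jk}]=0$. For $S\subset[n]$ we let $T_S$ be the sum of the $t_{ij}$ with $i<j$ in $S$, and we put $T_r=T_{[r]}$, $Y_r=T_r-T_{r-1}$. A representation $\rho$ is \emph{unitary} if the $\rho(s_i)$ are unitary and the $\rho(t_{ij})$ are Hermitian. We denote by $u\rho$ the representation obtained by multiplying every $\rho(t_{ij})$ by $u$.

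\begin{lemma}\label{derivative}
Let $R_u$ be a family of representations of $B_n$, analytic near $u=0$, such that $R_0(\s_1^2)=1$. There is a representation $\rho$ of $\AN$ such that
$$\rho(s_i)=R_0(\s_i),\qquad 2\pi\ii\,\rho(t_{i,i+1})=\partial_uR_u(\s_i^2)|_{u=0},\qquad 2\pi\ii\,\rho(T_r)=\partial_uR_u(\gamma_r)|_{u=0}.$$
\end{lemma}
\begin{proof}
For $p\in P_n$, write $R_u(p)=1+2\pi\ii u\,d(p)+O(u^2)$. The map $d$ factors through the abelianization of $P_n$ and is $\SN$-equivariant. Let $\rho(t_{ij})$ be its values on the standard generators. If $p$ and $p'$ commute, the terms of order $2$ in $[R_u(p),R_u(p')]=0$ give $[d(p),d(p')]=0$. The pairs $(\s_1^2,\s_3^2)$ and $(\s_1^2,\gamma_3)$ yield the defining relations.
\end{proof}

\subsection{Associators}

As in \cite{Ma}, $\Ass_\lambda(k)$ is the set of Drinfeld associators $\varphi(A,B)$ over $k$ whose hexagon equation involves $e^{\lambda A}$. They are exponentials of Lie series without linear term. One has $\Ass_\lambda=\Ass_{-\lambda}$, and $\varphi(uA,uB)\in\Ass_{u\lambda}$. We call $\varphi$ even if $\varphi(-A,-B)=\varphi(A,B)$. For a series $f=\sum f_ww$ in non-commuting variables we put $f^*(x)=\sum|f_w|x^{|w|}$, and we call $f$ \emph{convergent} if $f^*$ has a positive radius of convergence.

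We use the following results of Drinfeld \cite{Dr}, in which $\lambda\neq0$.

\medskip
\noindent(D1) For $\varphi\in\Ass_\lambda(\C)$, the formula
\begin{equation}\label{drinfeld}
\s_i\longmapsto\varphi(Y_i,t_{i,i+1})^{-1}\,s_i\,e^{\lambda t_{i,i+1}}\,\varphi(Y_i,t_{i,i+1})
\end{equation}
defines a morphism from $B_n$ to the units of the completion of $\AN$. It sends $\s_1$ to $s_1e^{\lambda t_{12}}$ and $\gamma_r$ to $e^{2\lambda T_r}$ (see \cite[\S2.4]{Ma}). Its composite with $h\rho$ is $\widehat{\varphi}(\rho)$.

\medskip
\noindent(D2) Let $G_0\sim z^A$ and $G_1\sim(1-z)^B$ be the normalized solutions at $0$ and $1$ of
\begin{equation}\label{fuchs}
G'=\Big(\frac Az+\frac B{z-1}\Big)G.
\end{equation}
The KZ associator $\Psi=G_1^{-1}G_0$ belongs to $\Ass_{\ii\pi}(\C)$ and has real coefficients. It is convergent (see \cite[\S2.3]{Ma}), and by the Frobenius method it extends holomorphically to all pairs of narrow matrices. There also exists an even element of $\Ass_1(\Q)$.

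\medskip
\noindent(D3) To $\varphi\in\Ass_\lambda(\C)$ is attached a Lie series $\xi_\varphi$, defined by
\begin{equation}\label{xi}
\partial_u\varphi(uA,uB)|_{u=1}=\varphi(A,B)\,\xi_\varphi\big(A,\varphi(A,B)^{-1}B\varphi(A,B)\big).
\end{equation}
The map $\varphi\mapsto\xi_\varphi$ is a bijection from $\Ass_\lambda(\C)$ to an \emph{affine} space of Lie series. This is \cite[proposition 5.2]{Dr}; see also \cite[\S3.1]{APS}.

\medskip
\noindent(D4) The pro-unipotent group $GRT_1(k)$ acts simply transitively on $\Ass_\lambda(k)$ by
$$(\varphi\cdot g)(A,B)=g(A,B)\,\varphi\big(A,g(A,B)^{-1}Bg(A,B)\big).$$
Its Lie algebra $\grt$ is a graded space of Lie series, defined over $\Q$. For $\psi\in\grt$, the one-parameter group $g_s=\exp(s\psi)$ satisfies $\partial_sg_s=g_s\,\psi(A,g_s^{-1}Bg_s)$. Moreover $[B,\psi(A,B)]+[C,\psi(A,C)]=0$ when $A+B+C=0$.

\subsection{Flows}

\begin{lemma}\label{trotter}
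Let $Z$ be a closed subset of a manifold. If the local flows of two smooth vector fields $v_+$ and $v_-$ preserve $Z$, then so does the local flow of $\frac12(v_++v_-)$.
\end{lemma}
\begin{proof}
For small $s$, the last flow at time $s$ is the limit of $\big(\exp(\frac s{2m}v_+)\exp(\frac s{2m}v_-)\big)^m$ as $m\to\infty$. The set of times at which a trajectory lies in $Z$ is therefore open and closed.
\end{proof}

\section{Associators on Hermitian matrices}

\subsection{Convergent even associators}

\begin{prop}\label{real}
There is a convergent even associator $\Theta\in\Ass_{\ii\pi}(\C)$, with real coefficients, such that $\xi_\Theta(a,b)=\frac12\big(\xi_\Psi(a,b)+\xi_\Psi(-a,-b)\big)$.
\end{prop}
\begin{proof}
The series $\xi_\Psi(-a,-b)$ is attached to $\Psi(-A,-B)\in\Ass_{\ii\pi}(\C)$, so $\Theta$ exists by (D3). Equation (\ref{xi}) determines $\Theta$ from $\xi_\Theta$ degree by degree. Hence $\Theta$ is real and even.

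Products, inverses and substitutions preserve convergence. Inverting $(a,b)=(A,\Psi^{-1}B\Psi)$ amounts to solving $B=b+f(a,B)$, where $f$ is convergent of order at least $2$. The solution is dominated by the solution $y(x)$ of $y=x+f^*(y)$ with $y(0)=0$, which is analytic by the implicit function theorem. Thus $\xi_\Psi$ and $\xi_\Theta$ are convergent. The left-hand side of (\ref{xi}) multiplies the terms of degree $d\geq1$ by $d$. It follows that $(\Theta-1)^*$ is dominated by the solution of
$$y=(1+y)\,\xi_\Theta^*\Big(x\,\frac{1+y}{1-y}\Big),\qquad y(0)=0,$$
and this solution is analytic for the same reason.
\end{proof}

\begin{prop}\label{rational}
There is an even $\psi\in\grt(\R)$, with $\psi^*$ entire, such that $g=\exp\psi$ satisfies
$$(\Theta\cdot g)(A,B)=\Phi(\ii\pi A,\ii\pi B)$$
for a convergent even associator $\Phi\in\Ass_1(\Q)$.
\end{prop}
\begin{proof}
Since $\Theta$ is real and even, $\Theta_1(A,B)=\Theta(A/\ii\pi,B/\ii\pi)$ belongs to $\Ass_1(\R)$. Choose an even $\Phi_0\in\Ass_1(\Q)$ and write $\Theta_1=\Phi_0\cdot\exp\eta$. By uniqueness, $\eta$ is even. For an even element $\chi=\sum\chi_d$ of $\grt(\R)$, we have $\Theta_1\cdot\exp\chi=\Phi_0\cdot\exp\eta'$, where $\eta'$ is given by the Campbell--Hausdorff formula. The element $\eta'$ is even, and $\eta'_d-\chi_d$ only depends on $\eta$ and on the $\chi_e$ with $e<d$. Rational points are dense in each homogeneous component of $\grt(\R)$. We can therefore choose $\chi_d$ inductively so that $\eta'_d$ is rational and $\chi_d^*(1)\leq1/d!$. Then $\Phi=\Phi_0\cdot\exp\eta'$ is rational and even, and we take $\psi(A,B)=\chi(\ii\pi A,\ii\pi B)$.

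Consider the equation $\partial_sg_s=g_s\psi(A,g_s^{-1}Bg_s)$ in the Banach algebra of series with norm $f^*(r)$. Its right-hand side is $O(r)$, uniformly on the ball $\|g_s-1\|\leq1/2$. For small $r$ the solution exists up to $s=1$. Hence $g$ is convergent, and so is $\Phi$.
\end{proof}

From now on $\psi$, $g$ and $\Phi$ are fixed, and we write $\Ph=\Theta\cdot g$. Using $\Ph$ at $h=1$ is the same as using $\Phi$ at $h=\ii\pi$.

\subsection{Triples and vector bundles}

Let $V$ be a Hermitian space of dimension $N$. We let $\cA$ be the set of triples $X=(A,B,C)$ of narrow endomorphisms of $V$ with $A+B+C=0$. We let $\cM$ be the set of triples $x=(a,b,c)$ of narrow endomorphisms with
\begin{equation}\label{product}
\ee(a)\,\ee(b)\,\ee(c)=1.
\end{equation}
Both are complex manifolds, with the first two entries as local coordinates.

A point $x\in\cM$ defines a flat bundle on $\PP^1\setminus\{0,1,\infty\}$. Following Deligne \cite{De}, we extend it to a bundle $E(x)$ on $\PP^1$, by means of the local frames in which the flat sections are the columns of $z^a$, $(1-z)^b$ and $z^{-c}$. Its degree is $\tr(a+b+c)$.

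For $X\in\cA$, the solution $G_0$ of (\ref{fuchs}) has local expressions
$$G_0=H_0(z)\,z^a=H_1(z)\,(1-z)^b=H_\infty(z)\,z^{-c},$$
where $H_p$ is holomorphic and invertible at $p$. Here $H_0(0)=1$, $H_1(1)=\Psi(A,B)$, $a=A$, $b=\Psi^{-1}B\Psi$, and $c$ is conjugate to $C$. We reach $\infty$ through the half-plane for which (\ref{product}) holds. This defines a holomorphic map $\kappa_\Psi:\cA\to\cM$.

\begin{lemma}\label{RH}
The map $\kappa_\Psi$ is an open embedding. Its image consists of the $x$ such that $E(x)$ is trivial. A linear map intertwines $X$ and $X'$ if and only if it intertwines $\kappa_\Psi(X)$ and $\kappa_\Psi(X')$.
\end{lemma}
\begin{proof}
For small $u$, the triple $\kappa_\Psi(uX)$ is given by universal series in $uA$ and $uB$. By analytic continuation in $u\in[0,1]$, an intertwiner of $X$ and $X'$ intertwines their images. Conversely, let $f$ intertwine the images, and let $G_0$, $\widetilde G_0$ be the solutions attached to $X$, $X'$. Then $\widetilde G_0fG_0^{-1}$ is single-valued and holomorphic on $\PP^1$, and it equals $f$ at $0$. It is thus constant, so that $f$ intertwines the residues.

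Taking $f=1$ shows that $\kappa_\Psi$ is injective. An injective holomorphic map between manifolds of the same dimension is an open embedding. The $H_p$ trivialize $E(\kappa_\Psi(X))$. Finally, if $E(x)$ is trivial, choose the trivialization which agrees with the given frame at $0$. The connection then takes the form (\ref{fuchs}), with $\kappa_\Psi(X)=x$.
\end{proof}

Suppose that $x\in\cM$ is Hermitian. The fibres of $E(x)$ at $0,1,\infty$ carry increasing filtrations, indexed by the eigenvalues of $a,b,c$. For a subbundle $E'$, let $\wt E'$ be the sum of the indices of the three induced filtrations, counted with multiplicities. The theorem of Mehta and Seshadri \cite{MS} (see \cite{Si} for arbitrary real weights) reads as follows in these conventions.

\medskip
\noindent(MS) Every subbundle of $E(x)$ satisfies $\deg E'\leq\wt E'$. Conversely, let $E$ be a bundle with three filtrations, each indexed by a set of diameter less than $1$. If $\deg E=\wt E$, and $\deg E'<\wt E'$ for all proper non-zero subbundles, then $E=E(x)$ as a filtered bundle, for some Hermitian $x\in\cM$.

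\subsection{Subcritical spectra}

A \emph{spectrum} $\sss$ is a triple of multisets of $N$ real numbers, with total sum zero. We let $\HH(\sss)$ be the set of Hermitian triples with these eigenvalues and sum zero, and $\UU(\sss)$ the set of Hermitian triples with these eigenvalues which satisfy (\ref{product}). Both sets are compact.

\begin{defi}
A spectrum $\sss$ is \emph{critical} if some $x\in\UU(\sss)$ has a stable subspace on which $\tr(a+b+c)\neq0$, or if two entries of one of its three multisets differ by $1$. It is \emph{subcritical} if $u\sss$ is not critical for any $u\in(0,1]$.
\end{defi}

Subcritical spectra are narrow. Criticality can be decided from the inequalities of \cite{AW,Be}, but the following test will be enough for us. Let $w_+$ be the sum of the three largest eigenvalues, one for each matrix, and let $-w_-$ be the sum of the three smallest ones.

\begin{lemma}\label{test}
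{\rm(i)} If $x\in\cM$ is Hermitian with $w_+<1$ and $w_-<1$, then $\tr(a+b+c)=0$.

\noindent{\rm(ii)} A narrow spectrum with $\min(w_+,w_-)<1$ is subcritical. If $\HH(\sss)\neq\emptyset$, this inequality implies that $\sss$ is narrow.
\end{lemma}
\begin{proof}
A summand $\mathcal O(d)$ of $E(x)$ is both a subbundle and a quotient, so $-w_-\leq d\leq w_+$ by (MS). This gives (i). For (ii), let $x\in\UU(u\sss)$ with $0<u\leq1$. The integers $d$ are all $\leq0$ or all $\geq0$, and their sum is zero. So $E(x)$ is trivial. A stable subspace defines a direct summand, which then has degree zero. Finally, if $A+B+C=0$ then $-\min\Sp A\leq\max\Sp B+\max\Sp C$. Hence the width of $A$ is at most $w_+$, and likewise at most $w_-$.
\end{proof}

\begin{prop}\label{trivial}
If $\sss$ is subcritical and $x\in\UU(\sss)$, then $E(x)$ is trivial.
\end{prop}
\begin{proof}
The bundle $E=E(x)$ has degree $0$. Assume that it is not trivial, so that it has subbundles of positive degree. For these, the ratio $\deg E'/\wt E'$ takes finitely many values, and they lie in $(0,1]$ by (MS). Let $u$ be the largest one, attained by $E_0$.

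We claim that $\deg E'\leq u\wt E'$ for every subbundle. If $\deg E'>0$, this is the definition of $u$. If $\deg E'\leq0$, then $\deg E'\leq u\deg E'\leq u\wt E'$. Thus $E$ is semistable after all the indices are multiplied by $u$, and $E_0$ realizes equality. Take a Jordan--H\"older filtration passing through $E_0$, and apply (MS) to its stable quotients. The direct sum of the resulting triples lies in $\UU(u\sss)$. The summand which comes from $E_0$ has trace $\deg E_0>0$. So $u\sss$ is critical, a contradiction.
\end{proof}

\subsection{The unitary flow}

\begin{theo}\label{triples}
Let $\varphi$ be $\Theta$ or $\Ph$, and let $\sss$, $\sss'$ be subcritical spectra, possibly of different sizes.
\begin{itemize}
\item[\rm(i)] For $X\in\HH(\sss)$, the function $u\mapsto\varphi(uA,uB)$ continues analytically along $[0,1]$, with unitary values. We denote its value at $1$ by $\varphi(X)$.
\item[\rm(ii)] There is a unique $c$ such that $\kappa_\varphi(X)=(A,\varphi(X)^{-1}B\varphi(X),c)$ belongs to $\UU(\sss)$. The map $\kappa_\varphi:\HH(\sss)\to\UU(\sss)$ is a homeomorphism, and $\kappa_\varphi(uX)$ is analytic in $u\in[0,1]$.
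\item[\rm(iii)] A linear map intertwines $X\in\HH(\sss)$ and $X'\in\HH(\sss')$ if and only if it intertwines $\kappa_\varphi(X)$ and $\kappa_\varphi(X')$.
\end{itemize}
\end{theo}
\begin{proof}
\emph{The vector field.} On $\kappa_\Psi(\cA)$, let $v_+$ be the image of the Euler field $\dot X=X$, and put
$$\xi_+(\kappa_\Psi(X))=\Psi(A,B)^{-1}\partial_u\Psi(uA,uB)|_{u=1}.$$
The field $v_+$ is given by $\dot a=a$, $\dot b=b+[b,\xi_+]$. The map $x\mapsto x^\dagger=(a^\dagger,b^\dagger,c^\dagger)$ is an involution of $\cM$, because $\ee(a^\dagger)=(\ee(a)^\dagger)^{-1}$. It transforms $v_+$ into a field $v_-$ of the same form, with $\xi_-(x)=-\xi_+(x^\dagger)^\dagger$. On the open set $\Omega=\kappa_\Psi(\cA)\cap\kappa_\Psi(\cA)^\dagger$ we define
$$v=\tfrac12(v_++v_-),\qquad \xi=\tfrac12(\xi_++\xi_-).$$
They are holomorphic. The field $v$ is invariant under the involution, so its flow preserves Hermitian triples. On these, $\xi$ is anti-Hermitian.

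Each of the functions $\tr a^k$, $\tr b^k$, $\tr c^k$ is an eigenfunction of $v_+$ and $v_-$ for the eigenvalue $k$. The same then holds for $v$. Hence the flow of $v$ at time $\log u$ multiplies all eigenvalues by $u$. For $0<u_0<1$, the union of the $\UU(u\sss)$ for $u_0\leq u\leq1$ is compact, and it lies in $\Omega$ by proposition \ref{trivial} and lemma \ref{RH}. It follows that the flow defines a homeomorphism $\UU(u_0\sss)\to\UU(\sss)$.

\smallskip
\emph{The case of $\Theta$.} Near $0$, the function $\xi_+$ is the sum of the series $\xi_\Psi(a,b)$. As this is a real Lie series, $\xi_-$ is the sum of $\xi_\Psi(-a,-b)$. So $\xi$ is the sum of $\xi_\Theta$. For small $X$, define $\kappa_\Theta(X)$ by the formula in (ii), with $c$ small. This is a local biholomorphism tangent to the identity. It commutes with $\dagger$ because $\Theta$ is real and even. By (\ref{xi}) it sends the Euler field to $v$. The function $\tr c^k$ is therefore homogeneous of degree $k$ in $X$, hence equal to $\tr C^k$. We conclude that $\kappa_\Theta$ is a homeomorphism $\HH(u_0\sss)\to\UU(u_0\sss)$ for small $u_0$.

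For $X\in\HH(\sss)$, the flow extends $x(u)=\kappa_\Theta(uX)$ analytically to $u\in[0,1]$. The linear equation
\begin{equation}\label{transport}
u\,\partial_u\Theta(uX)=\Theta(uX)\,\xi(x(u))
\end{equation}
then extends $\Theta(uX)$, with unitary values. The formula in (ii) persists by analytic continuation. This proves (i) and (ii).

An intertwiner of $X$ and $X'$ intertwines $x(u)$ and $x'(u)$ for small $u$, hence for all $u$. For the converse, fix a linear map $f$ and let $Z_f$ be the closed set of pairs $(x,x')\in\Omega\times\Omega'$ which it intertwines. By lemma \ref{RH}, the flow of $v_+$ preserves $Z_f$. The same statement for $f^\dagger$ shows that the flow of $v_-$ preserves $Z_f$. By lemma \ref{trotter}, so does the flow of $v$. Since $X=\lim_{u\to0}x(u)/u$, we get (iii).

\smallskip
\emph{The case of $\Ph$.} Consider the entire vector field $\dot A=0$, $\dot B=[B,\psi(A,B)]$. By (D4) it satisfies $\dot C=[C,\psi(A,C)]$. As $\psi$ is real and even, its values on Hermitian pairs are anti-Hermitian. The flow thus preserves each compact set $\HH(\sss)$, and it is complete there. By (D4), $g(A,B)$ extends to a unitary real-analytic function on all Hermitian pairs, and the flow at time $1$ is $\kappa_g:(A,B)\mapsto(A,g^{-1}Bg)$. This map does not change intertwiners, because the field is tangent to the linear space of pairs $(X,X')$ intertwined by a given $f$. We conclude from the identities $\Ph(X)=g(X)\,\Theta(\kappa_g(X))$ and $\kappa_{\Ph}=\kappa_\Theta\circ\kappa_g$.
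\end{proof}

For a subcritical $\sss$, the bijection $X\mapsto x=\kappa_\varphi(X)$ has two properties which any dictionary should have.
\begin{itemize}
\item[(a)] A map which intertwines $(\ee(a),\ee(b))$ and $(\ee(a'),\ee(b'))$ also intertwines $X$ and $X'$.
\item[(b)] A subspace stable under $X$ is stable under $x$, and the two restrictions have the same eigenvalues.
\end{itemize}
The first one follows from (iii), since $x$ and $x'$ have the same narrow spectra. The second one holds because the eigenvalues of the restriction of $\kappa_\varphi(uX)/u$ vary continuously in a finite set. These properties single out the subcritical range.

\begin{prop}\label{optimal}
Assume that $\HH(\sss)\neq\emptyset$, that $\sss$ is critical, and that $u\sss$ is not critical for $0<u<1$. Then no surjection $\HH(\sss)\to\UU(\sss)$ satisfies {\rm(a)} and {\rm(b)}.
\end{prop}
\begin{proof}
Suppose first that $x\in\UU(\sss)$ has a stable subspace with non-zero trace, and let $X$ be a preimage of $x$. By (a), the orthogonal projection onto this subspace commutes with $X$. By (b) the trace is zero, a contradiction.

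Otherwise two eigenvalues, say of $a$, differ by $1$. By theorem \ref{triples} and compactness, $\UU(\sss)$ has an element $x$. Exchange the eigenvalues of $a$ on two corresponding eigenvectors. We get $x'\neq x$ in $\UU(\sss)$, with the same exponentials. Property (a), applied to the identity map, forces preimages of $x$ and $x'$ to coincide. This is absurd.
\end{proof}

\section{Unitary representation theory}

\subsection{Systems of logarithms}

We regard $B_n$ as the mapping class group of a disc with $n$ punctures. A \emph{curve} is an isotopy class of simple closed curves surrounding at least one puncture. Let $\alpha_r$ be the round curve around $[r]$. The Dehn twist along $\alpha_r$ is $\gamma_r$, and every curve is in the orbit of some $\alpha_r$.

\begin{defi}
A \emph{system of logarithms} for a representation $R$ of $B_n$ is a family $L=(L_\alpha)$ of diagonalizable endomorphisms with real eigenvalues, indexed by the curves, such that
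$$L_{\alpha_1}=0,\qquad \ee(L_{\alpha_r})=R(\gamma_r),\qquad L_{\beta(\alpha)}=R(\beta)L_\alpha R(\beta)^{-1}\quad(\beta\in B_n),$$
and such that $L_\alpha$ and $L_{\alpha'}$ commute when $\alpha$ and $\alpha'$ are disjoint. We write $L_r=L_{\alpha_r}$. The pair $(R,L)$ is \emph{unitary} if $R$ is unitary and the $L_r$ are Hermitian.
\end{defi}

Two non-empty subsets $S,S'$ of $[n]$ are \emph{compatible} if they are nested or disjoint. They are then surrounded by disjoint curves $\alpha,\alpha'$, and this pair is unique up to the action of $P_n$. Given an eigenspace $U$ of $L_n$, we can thus define
$$\ell(S')=\tr_U(L_{\alpha'}),\qquad \ell_S(S')=\tr_U(L_\alpha L_{\alpha'}).$$
For a function $f$ of subsets and for disjoint non-empty $I,J,K$, we put
$$\Delta f(I,J,K)=f(I\cup J)+f(J\cup K)+f(I\cup K)-f(I)-f(J)-f(K)-f(I\cup J\cup K).$$
The function $S\mapsto T_S$ satisfies $\Delta T=0$. This is the infinitesimal form of the lantern relation.

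\begin{defi}
The system $L$ is \emph{balanced} if, for every $U$, one has $\Delta\ell=0$, and $\Delta\ell_S(I,J,K)=0$ whenever $S$ is compatible with the seven sets involved.
\end{defi}

For $2\leq i\leq n-1$, an \emph{$i$-block} is a common eigenspace $W$ of the $L_r$, $r\neq i$. Let $b_i$ be the logarithm attached to the round curve around $\{i,i+1\}$, and put
$$a_i=L_i-L_{i-1},\qquad c_i=-R(\s_i)^{-1}a_{i+1}R(\s_i)=R(\s_i)^{-1}a_iR(\s_i)-(L_{i+1}-L_{i-1}).$$
These operators and $R(\s_i)$ preserve the $i$-blocks. The relation $\delta_{i+1}=\s_i\delta_i\s_i$ shows that $(a_i,b_i,c_i)$ satisfies (\ref{product}). Its restrictions $x_{i,W}$ to the $i$-blocks are called the \emph{triples of $(R,L)$}.

Similarly, let $\rho$ be a representation of $\AN$ such that the $\rho(T_r)$ are diagonalizable with real eigenvalues. Its $i$-blocks are the common eigenspaces of the $\rho(T_r)$, $r\neq i$. Its \emph{triples} $X_{i,W}$ are the restrictions to these of the image of $(Y_i,\,t_{i,i+1},\,-Y_i-t_{i,i+1})$.

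\begin{defi}
A unitary representation $\rho$, or a unitary pair $(R,L)$, is \emph{subcritical} if $\rho(t_{12})$, respectively $L_2$, is narrow, and if the eigenvalues of each of its triples form a subcritical spectrum.
\end{defi}

\begin{lemma}\label{forward}
Assume either that $\varphi=\Psi$ and the triples of $\rho$ are narrow, or that $\varphi\in\{\Theta,\Ph\}$ and $\rho$ is unitary and subcritical. Then formula {\rm(\ref{drinfeld})}, with $\varphi$ evaluated block by block, defines a representation $R$ of $B_n$. It has a balanced system of logarithms with $L_r=\rho(T_r)$ and $x_{i,W}=\kappa_\varphi(X_{i,W})$. In the second case $(R,L)$ is unitary and subcritical.
\end{lemma}
\begin{proof}
The matrices $R_u(\s_i)$ attached to $u\rho$ are analytic in $u\in[0,1]$. For small $u$, (D1) shows that they define a representation. The principal logarithms of the Dehn twists then form a system with $L_r=u\rho(T_r)$, whose triples are the $\kappa_\varphi(uX_{i,W})$. All these identities between the $R_u(\beta)$ and the $uR_u(\beta)\rho(T_r)R_u(\beta)^{-1}$ extend to $[0,1]$.

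The number $u^{-2}\ell_S(S')$ is the trace of a product of two commuting matrices with fixed eigenvalues. It is continuous in $u$ and takes finitely many values. So it equals its limit $\tr_U\rho(T_ST_{S'})$ at $u=0$. In the same way $u^{-1}\ell(S')=\tr_U\rho(T_{S'})$. Since $\Delta T=0$, the system is balanced. The last assertion follows from theorem \ref{triples}.
\end{proof}

We denote this pair $(R,L)$, and also the representation $R$, by $\varphi[\rho]$. Thus $\Ph[\rho]$ is the analytic continuation of $\widehat\Phi(\rho)$ along the segment from $h=0$ to $h=\ii\pi$.

\subsection{A Riemann--Hilbert criterion}

Let $\Mb=\Mb_{0,n+1}$ be the space of stable rational curves with marked points $z_1,\dots,z_n,\infty$. Its boundary divisors $D_S$ are indexed by the subsets of $[n]$ with $2\leq|S|\leq n-1$. Two of them meet if and only if the subsets are compatible. A one-dimensional stratum $F$ has a component with four special points, which determines three disjoint subsets $I,J,K$ of $[n]$. We recall two facts from \cite{Ke,KM}. First, these strata span $H_2(\Mb,\Q)$, and those contained in $D_S$ span $H_2(D_S,\Q)$. Second, if $f$ vanishes on singletons and on $[n]$, then
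\begin{equation}\label{intersection}
F\cdot\sum_Sf(S)D_S=\Delta f(I,J,K).
\end{equation}

The functions $q_r=(z_r-z_1)/(z_{r+1}-z_1)$, $2\leq r\leq n-1$, are coordinates at the point $o=\bigcap D_{[r]}$, and $q_r$ is a local equation of $D_{[r]}$. We let $F_i\simeq\PP^1$ be the intersection of the $D_{[r]}$ for $r\neq i$. It has the coordinate $q_i$.

\begin{lemma}\label{bundle}
Let $E$ be a vector bundle on $\Mb$ with $c_1(E)=0$ and $\ch_2(E)=0$ in rational cohomology. If $E$ is trivial on the $F_i$ and on their translates under $\SN$, then $E$ is trivial.
\end{lemma}
\begin{proof}
For $n=3$ we have $\Mb=F_2$. For $n\geq4$, let $p:\Mb\to\Mb_{0,n}$ forget $z_n$. The divisor $\Sigma=D_{[n-1]}$ is a section of $p$, and $E|_\Sigma$ is trivial by induction. The fibre of $p$ over the point $o$ of $\Mb_{0,n}$ is a chain of translates of $F_2,\dots,F_{n-1}$. So $E$ is trivial on this fibre, and $E(-\Sigma)$ has no cohomology on it.

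It follows that $Rp_*E(-\Sigma)$ is represented by a map $K^0\to K^1$ between vector bundles of the same rank, which is invertible at $o$. The divisor of its determinant has class $-c_1(Rp_*E(-\Sigma))$. By the Grothendieck--Riemann--Roch theorem, this class only depends on the rank of $E$, on $c_1(E)$ and on $\ch_2(E)$. It is therefore the same as for a trivial bundle, namely zero. An effective divisor of class zero on a projective variety is empty. Hence $Rp_*E(-\Sigma)=0$, and $H^0(E)\to H^0(E|_\Sigma)$ is bijective.

The evaluation map $H^0(E)\otimes\mathcal O\to E$ is then invertible along $\Sigma$. The divisor of its determinant has class $c_1(E)=0$, so it is invertible everywhere.
\end{proof}

\begin{prop}\label{KZ}
Let $R$ be a representation of $B_n$, not necessarily unitary, with a balanced system of logarithms $L$. Assume that its triples are narrow and that the bundles $E(x_{i,W})$ are trivial. Then $(R,L)=\Psi[\rho]$ for a representation $\rho$ with narrow triples.
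\end{prop}
\begin{proof}
We may assume that $L_n$ is a scalar $\binom n2\mu$. Multiply each $R(\s_i)$ by $e^{-\ii\pi\mu}$, and subtract $\binom r2\mu$ from $L_r$. This preserves the hypotheses, and it corresponds to subtracting $\mu$ from each $\rho(t_{ij})$. So we may assume $L_n=0$. Then $R$ defines an $\SN$-equivariant flat bundle on $M_{0,n+1}$. We identify the space $V$ of $R$ with its flat sections over the chamber $z_1<\dots<z_n$.

\smallskip
\emph{The extension.} Near a boundary point, the divisors $D_S$ have local equations $q_S$, and their monodromies are the twists along disjoint curves $\alpha_S$. We extend the bundle by means of the frame in which the flat sections are the columns of $\prod q_S^{L_{\alpha_S}}$. By the axioms of a system of logarithms, these extensions glue to an equivariant bundle $E$ on $\Mb$ with a logarithmic connection. The residue formula \cite[appendix B]{EV} gives
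$$c_1(E)=\sum_S\ell(S)D_S,\qquad 2\ch_2(E)=\sum_SD_S\cdot\sum_{S'}\ell_S(S')D_{S'},$$
where $S'$ runs over the sets compatible with $S$. Since $L$ is balanced, (\ref{intersection}) shows that $c_1(E)=0$, and that $\sum\ell_S(S')D_{S'}$ restricts to zero in $H^2(D_S)$. Hence $\ch_2(E)=0$.

\smallskip
\emph{Triviality.} Put $z=q_i$. The restriction $E|_{F_i}$ splits according to the eigenvalues of the residues along the $D_{[r]}$, $r\neq i$, that is, according to the $i$-blocks. After removing the factor $z^{L_{i-1}}\prod_{r\neq i}q_r^{L_r}$, the flat sections have exponent $a_i$ at $z=0$ and $b_i$ at $z=1$. At $z=\infty$, the local equations of the divisors are obtained by applying $s_i$, which acts by
\begin{equation}\label{swap}
(q_{i-1},q_i,q_{i+1})\longmapsto(q_{i-1}z,\,1/z,\,q_{i+1}z).
\end{equation}
Here $q_1$ and $q_n$ are to be omitted, in accordance with $L_1=L_n=0$. The exponent of $1/z$ is therefore $R(\s_i)^{-1}L_iR(\s_i)-L_{i+1}=c_i$. Thus $E|_{F_i}=\bigoplus_WE(x_{i,W})$ is trivial. By equivariance and lemma \ref{bundle}, $E$ is trivial.

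Identify $H^0(E)$ with $V$ by means of the frame at $o$. The group $\SN$ acts on it. The connection has the form $\dd-\sum_{j<k}\rho(t_{jk})\,\dd\log(z_j-z_k)$ with $\sum\rho(t_{jk})=0$, since all logarithmic forms on $\Mb$ are of this type. Flatness and equivariance mean that $\rho$ is a representation of $\AN$. The residues at $o$ give $\rho(T_r)=L_r$.

\smallskip
\emph{The monodromy.} What remains is Drinfeld's computation. We have $z_k-z_j=(z_k-z_1)(1-q_j\cdots q_{k-1})$ for $2\leq j<k$. After removing the same factor as above, the flat sections therefore satisfy (\ref{fuchs}) along $F_i$, with $(A,B,C)=X_{i,W}$ on the block $W$. By construction of $E$ they have the forms $H_0z^{a_i}$, $H_1(1-z)^{b_i}$ and $H_\infty z^{-c_i}$, with $H_0(0)=1$. So $X_{i,W}$ is narrow, $\kappa_\Psi(X_{i,W})=x_{i,W}$, and $H_1(1)$ is the blockwise value $\Psi_i$ of $\Psi$.

By (\ref{swap}), $s_i$ fixes the point $z=1$ of $F_i$. To first order it changes the sign of $1-z$ and fixes the other coordinates. The braid $\s_i$ is the corresponding positive half-turn. Comparing leading terms at this point gives $\rho(s_i)\Psi_iR(\s_i)=\Psi_ie^{\ii\pi b_i}$, which is formula (\ref{drinfeld}). For $i=1$ the same argument applies at the point $o$, where $s_1$ changes the sign of $q_2$ to first order.
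\end{proof}

\subsection{The dictionary}

\begin{theo}\label{main}
Let $V$ be a Hermitian space. The map $\rho\mapsto\Ph[\rho]$ is a bijection from the subcritical unitary representations of $\AN$ on $V$ to the balanced subcritical unitary pairs $(R,L)$ on $V$. If $\rho$ and $\rho'$ are subcritical and unitary, with images $R$ and $R'$, then
$$\Hom_{\AN}(\rho,\rho')=\{f\in\Hom_{B_n}(R,R')\ \mid\ f\rho(t_{12})=\rho'(t_{12})f\}.$$
This is the whole of $\Hom_{B_n}(R,R')$ if no eigenvalue of $\rho(t_{12})$ differs from an eigenvalue of $\rho'(t_{12})$ by a non-zero integer. In particular $\rho$ and $R$ have the same stable subspaces. The correspondence commutes with duals, and with direct sums and tensor products whenever these are subcritical.
\end{theo}
\begin{proof}
\emph{Surjectivity for $\Theta$.} Let $(R,L)$ be unitary, balanced and subcritical. We keep fixed the $L_r$, their blocks, and $\epsilon_1=R(\s_1)e^{-\ii\pi L_2}$. Let $\mathcal N$ be the manifold whose points consist of a real number $u>0$ and, for each $i$-block $W$, of a triple $x'_{i,W}$ in the set $\Omega$ of $W$ and an element $\epsilon_{i,W}\in GL(W)$. To such a point we attach the matrices
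$$R'(\s_1)=\epsilon_1e^{\ii\pi uL_2},\qquad R'(\s_i)=\bigoplus_W\epsilon_{i,W}\,e^{\ii\pi b'_{i,W}}\quad(i\geq2).$$
Let $Z\subset\mathcal N$ be the set of points for which $R'$ is a representation, and admits a balanced system of logarithms with $L'_r=uL_r$ and with triples $x'_{i,W}$. Such a system is obtained from the $uL_r$ by conjugation. So $Z$ is defined by equations between continuous functions, and it is closed. By proposition \ref{trivial}, the pair $(R,L)$ gives a point of $Z$ with $u=1$.

Define two vector fields $\tilde v_\pm$ on $\mathcal N$ by
$$\dot u=u,\qquad \dot x'_{i,W}=v_\pm(x'_{i,W}),\qquad \dot\epsilon_{i,W}=[\epsilon_{i,W},\xi_\pm(x'_{i,W})].$$
By proposition \ref{KZ}, every point of $Z$ comes from some $\Psi[\rho']$. For small $s$, the pairs $\Psi[e^s\rho']$ define a path in $Z$, by lemma \ref{forward}. Along this path $x'_{i,W}=\kappa_\Psi(e^sX'_{i,W})$, and $\epsilon_{i,W}$ is the conjugate $\Psi^{-1}\rho'(s_i)\Psi$, where $\Psi$ is evaluated at $e^sX'_{i,W}$. It is thus a trajectory of $\tilde v_+$, and the flow of $\tilde v_+$ preserves $Z$.

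The involution $(u,x',\epsilon)\mapsto(u,x'^\dagger,(\epsilon^\dagger)^{-1})$ replaces $R'$ by $(R'^\dagger)^{-1}$ and $L'_\alpha$ by its adjoint. It preserves $Z$ and exchanges $\tilde v_+$ and $\tilde v_-$. By lemma \ref{trotter}, the flow of $\tilde v=\frac12(\tilde v_++\tilde v_-)$ preserves $Z$.

By theorem \ref{triples} we can write $x_{i,W}=\kappa_\Theta(X_{i,W})$. By (\ref{transport}), the trajectory of $\tilde v$ through $(R,L)$ is given for $0<u\leq1$ by
$$x_{i,W}(u)=\kappa_\Theta(uX_{i,W}),\qquad \epsilon_{i,W}(u)=\Theta(uX_{i,W})^{-1}\,s_{i,W}\,\Theta(uX_{i,W}),$$
with constant unitary matrices $s_{i,W}$. It lies in $Z$. We obtain a family $R_u$ of unitary representations, analytic on $[0,1]$, with $R_1=R$, $R_u(\gamma_r)=\ee(uL_r)$ and $R_u(\s_i^2)=\ee(b_i(u))$. Lemma \ref{derivative} provides a unitary representation $\rho$ with $\rho(T_r)=L_r$, $\rho(s_1)=\epsilon_1$ and $\rho(s_i)=\bigoplus s_{i,W}$, whose triples are the $X_{i,W}$. It is subcritical, and $\Theta[\rho]=(R,L)$.

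\smallskip
\emph{Surjectivity for $\Ph$.} For a unitary $\rho$, put $g_i=g(\rho(Y_i),\rho(t_{i,i+1}))$. We claim that there is a unitary representation $\rho^g$ with
$$\rho^g(s_i)=g_i^{-1}\rho(s_i)g_i,\qquad \rho^g(t_{i,i+1})=g_i^{-1}\rho(t_{i,i+1})g_i,\qquad \rho^g(T_r)=\rho(T_r).$$
When the $\rho(t_{ij})$ are small, this is lemma \ref{derivative}, applied to the family which (D1) attaches to the associators $\Theta(uA,uB)\cdot g\in\Ass_{\ii\pi u}(\C)$. The general case follows by analytic continuation along the ray of $\rho$. The same construction with $g^{-1}$ gives the inverse map. The representations $\rho$ and $\rho^g$ have the same blocks, and their triples have the same spectra. Since $\Ph[\rho]=\Theta[\rho^g]$, surjectivity follows.

\smallskip
\emph{Intertwiners.} An intertwiner of $\rho$ and $\rho'$ intertwines $R$ and $R'$, by analytic continuation. Conversely, let $f\in\Hom_{B_n}(R,R')$ intertwine $L_2$ and $L'_2$. We first show that it intertwines all the $L_r$.

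Assume this for $r\leq i$. Let $f_0:W\to W'$ be a non-zero component of $f$ between two $i$-blocks, and let $\nu$, $\nu'$ be the values of $L_{i+1}-L_{i-1}$, $L'_{i+1}-L'_{i-1}$ on them. Then $f_0$ intertwines $(a_i,b_i,c_i+\nu)$ and $(a'_i,b'_i,c'_i+\nu')$. It identifies the stable subspace $(\ker f_0)^\perp$ of $W$ with the stable subspace $f_0(W)$ of $W'$. By subcriticality, $a_i+b_i+c_i$ and $a'_i+b'_i+c'_i$ have trace zero on these subspaces. Hence $\nu=\nu'$, and $f$ intertwines $L_{i+1}$ and $L'_{i+1}$.

So $f$ maps blocks to blocks and intertwines the triples. By theorem \ref{triples} it intertwines the $X_{i,W}$, hence the $\Ph(X_{i,W})$. Formula (\ref{drinfeld}) then shows that it intertwines $\rho(s_i)$ and $\rho'(s_i)$. This proves the formula for $\Hom$. Taking $f=1$ gives injectivity.

In the absence of non-zero integer differences, one polynomial expresses $L_2$ and $L'_2$ in terms of $R(\s_1^2)$ and $R'(\s_1^2)$. The condition on $t_{12}$ is then automatic. This applies to $\rho'=\rho$, because $L_2$ is narrow. Hence $\rho$ and $R$ commute with the same orthogonal projections.

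\smallskip
\emph{Operations.} The map $x\mapsto-\bar x$ sends $\UU(\sss)$ onto $\UU(-\sss)$, so the dual of a subcritical representation is subcritical. The three compatibilities hold for $u\rho$ and $u\rho'$ when $u$ is small, by \cite[theorem 1]{Ma}. They extend to $u=1$ by analytic continuation.
\end{proof}

\section{Basic applications}

\subsection{Small spectrum}

When the spectrum of one generator is small, all the auxiliary conditions are automatic.

\begin{theo}\label{arc}
Let $\Lambda\subset\R$ be a closed interval of length $\tau$. Let $\mathcal I(\Lambda)$ be the category of unitary representations of $\AN$ with $\Sp\rho(t_{12})\subset\Lambda$, and $\mathcal R(\Lambda)$ the category of unitary representations of $B_n$ with $\Sp R(\s_1^2)\subset\ee(\Lambda)$.
\begin{itemize}
\item[\rm(i)] If $\tau<2/(2n-3)$, then $\rho\mapsto\Ph[\rho]$ is defined on all of $\mathcal I(\Lambda)$, and it is a fully faithful functor to $\mathcal R(\Lambda)$.
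\item[\rm(ii)] If $\tau<1/(2n-3)$, it is an isomorphism of categories $\mathcal I(\Lambda)\to\mathcal R(\Lambda)$.
\end{itemize}
\end{theo}
\begin{proof}
(i) In a triple $X_{i,W}$, the widths of $A$ and $B$ are at most $(i-1)\tau$ and $\tau$. The matrix $C$ is the restriction of $-\rho(s_iY_{i+1}s_i)$, and $\rho(Y_i+Y_{i+1})$ is a scalar on $W$. So $C$ has the same width as $A$. The sum of the three widths is $w_++w_-$, and it is at most $(2n-3)\tau<2$. By lemma \ref{test}, $\rho$ is subcritical, and theorem \ref{main} applies.

(ii) Let $R\in\mathcal R(\Lambda)$. We have to endow it with balanced subcritical logarithms.

Let $M$ and $M'$ be unitary, with spectra in $\ee(\Lambda_1)$ and $\ee(\Lambda_2)$, where the intervals have total length less than $1$. Then $\Sp(MM')\subset\ee(\Lambda_1+\Lambda_2)$. Indeed, we may centre both intervals at $0$. Then $M$ and $M'$ move each unit vector by angles at most $\pi|\Lambda_1|$ and $\pi|\Lambda_2|$, and the triangle inequality on the sphere applies.

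Hence $R(\delta_r)=\ee(y_r)$, with $y_r$ Hermitian and $\Sp y_r\subset(r-1)\Lambda$. As $y_r$ is a polynomial in $R(\delta_r)$, the $y_r$ commute, and $y_r$ commutes with $R(\s_j)$ for $j\neq r-1,r$. The width of $y_r+y_{r+1}$ is at most $(2n-3)\tau<1$. This sum is therefore a polynomial in $R(\delta_r\delta_{r+1})$, and it commutes with $R(\s_r)$. It follows that $L_r=y_2+\dots+y_r$ is a central element of the algebra spanned by $R(B_r)$. The stabilizer of $\alpha_r$ is generated by $B_r$ and by mapping classes supported outside $\alpha_r$, and the latter commute with $B_r$. So the $L_r$ extend by conjugation to a system of logarithms.

The three entries of $x_{i,W}$ have spectra in $(i-1)\Lambda$, $\Lambda$ and $-i\Lambda$. They are narrow and $w_\pm\leq i\tau<1$. By lemma \ref{test}, the pair $(R,L)$ is subcritical.

We prove that it is balanced, starting with the case $K=\{k\}$. Choose curves around the seven sets which form a lantern, and write $L(S')$ for the logarithm attached to $S'$. For $S'=I,J,I\cup J$, the operator $y(S')=L(S'\cup\{k\})-L(S')$ is conjugate to $y_{|S'|+1}$. Up to exchanging $I$ and $J$, the lantern relation says that the triple $(y(I),y(J),-y(I\cup J))$ satisfies (\ref{product}). It is narrow, with $w_\pm\leq|I\cup J|\tau<1$, and its sum is $\Delta L(I,J,K)$. If $S$ is compatible with the seven sets, it is surrounded by a curve $\alpha$ disjoint from the seven curves. Apply lemma \ref{test}(i) on each common eigenspace of $L_\alpha$ and $L_n$. This gives $\Delta\ell(I,J,K)=\Delta\ell_S(I,J,K)=0$.

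In general, by symmetry we may assume that $K$ does not contain $S$. We conclude by induction on $|K|$, using the identity
$$\Delta f(I,J,K'\cup\{k\})=\Delta f(I,J,K')+\Delta f(I\cup K',J,\{k\})-\Delta f(K',J,\{k\}),$$
in which all the sets remain compatible with $S$.
\end{proof}

\subsection{Iwahori--Hecke algebras and sharpness}

Let $\lambda$ be a partition of $n$ which is neither a row nor a column, and let $m$ be its largest hook length. On the corresponding irreducible unitary representation of $\SN$, put $\rho_u(t_{ij})=u\,(i\ j)$ with $u>0$. The $Y_i$ act on the Young basis by $u$ times the contents. The $i$-blocks have dimension $1$ or $2$. A block of dimension $2$ is spanned by two tableaux which differ by exchanging $i$ and $i+1$. If $k$ and $k'$ are the contents of these two boxes, its spectrum is
$$u\,\big(\{k,k'\},\{1,-1\},\{-k,-k'\}\big).$$
So $w_\pm=(d+1)u$, where $d=|k-k'|$. The largest value of $d$ is $m-1$, attained by the two ends of the largest hook. By lemma \ref{test} and theorem \ref{main}, $\Ph[\rho_u]$ is an irreducible unitary representation for $0<u<1/m$. The $\s_i$ act with eigenvalues $e^{\ii\pi u}$ and $-e^{-\ii\pi u}$.

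This is the range found by Wenzl \cite{We}, and it cannot be exceeded. Indeed, let $R$ be unitary with these eigenvalues, and let $v$ be a unit vector on which $\delta_i$ and $\delta_{i+1}$ act by $\ee(uk)$ and $\ee(uk')$. The relations $\s_i\delta_i=\delta_{i+1}\s_i^{-1}$ and $R(\s_i)-R(\s_i)^{-1}=2\ii\sin\pi u$ give
$$|\langle R(\s_i)v,v\rangle|=\frac{|\sin\pi u|}{|\sin\pi du|}.$$
For $d=m-1$ and $1/m<u<1/(m-1)$ this exceeds $1$, which is impossible.

For $\lambda=[n-1,1]$ we have $m=n$, and $\rho_u(t_{12})$ has width $2u$. So neither constant in theorem \ref{arc} can be replaced by a number larger than $2/n$. In particular (i) is optimal for $n=3$.

Assertion (ii) is also optimal for $n=3$. Take $\lambda=[2,1]$ and $u$ slightly less than $1/3$. The irreducible representation $R=\Ph[\rho_u]$ belongs to $\mathcal R([u,1-u])$, and this interval has length slightly more than $1/3$. The eigenvalues of $R(\s_1)$ are $e^{\ii\pi u}$ and $e^{\ii\pi(1-u)}$. A preimage $\rho\in\mathcal I([u,1-u])$ would thus satisfy $\rho(s_1)=1$. All the $\rho(t_{ij})$ would then be equal and $R$ would be abelian, a contradiction.

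\subsection{Non-unitary representations}

Without any unitarity assumption, convergence gives a numerical form of \cite[theorem 1]{Ma}. No twist of the field of coefficients is needed.

\begin{prop}\label{small}
There is $\varepsilon_n>0$, depending only on $n$ and $\Phi$, with the following property. Let $\rho$, $\rho'$ be representations of $\AN$ on normed spaces, and let $h\in\C^\times$ be such that all the $h\rho(t_{ij})$ and $h\rho'(t_{ij})$ have norm less than $\varepsilon_n$. Then $\widehat\Phi(\rho)$ and $\widehat\Phi(\rho')$ converge at $h$ to representations $R$ and $R'$. One has $R(\C B_n)=\rho(\AN)$ and $\Hom_{B_n}(R,R')=\Hom_{\AN}(\rho,\rho')$.
\end{prop}
\begin{proof}
Convergence and the inclusion $R(\C B_n)\subset\rho(\AN)$ follow from proposition \ref{rational}. Put $A=h\rho(Y_i)$ and $B=h\rho(t_{i,i+1})$. For $\varepsilon_n$ small, $2A$ and $2\Phi(A,B)^{-1}B\Phi(A,B)$ are the principal logarithms of $R(\delta_i)$ and $R(\s_i^2)$. As in the proof of proposition \ref{real}, $B$ is a universal convergent series in these two matrices. So $A$, $B$ and $\Phi(A,B)$ belong to $R(\C B_n)$, and then so does $\rho(s_i)$, by (\ref{drinfeld}). The equality of the two algebras for $\rho\oplus\rho'$ gives the assertion on intertwiners.
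\end{proof}

\end{document}
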